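# Zero Divisors for the External Product of Cycles Modulo a Prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take an algebraic cycle modulo a prime $\ell$ on a smooth complex projective variety. We prove that its external product with some nonzero cycle on another such variety vanishes if and only if it is numerically trivial modulo $\ell$. In particular, for every $\ell$, the Künneth map for Chow groups modulo $\ell$ can fail to be injective. We determine the dimensions in which this happens. We also show that the injectivity theorems of Schoen and of Schreieder become false if their genericity hypotheses are removed.

## Introduction

Fix a prime $\ell$, and put $\mathrm{Ch}^p(X)=\mathrm{CH}^p(X)/\ell$, $\mathrm{Ch}(X)=\bigoplus_p\mathrm{Ch}^p(X)$. For smooth complex projective varieties $X,Y$, the external product defines a map
$$\mu_{X,Y}:\mathrm{Ch}(X)\otimes\mathrm{Ch}(Y)\to\mathrm{Ch}(X\times Y).$$
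It is well known that this map need not be surjective. Our subject is whether it is injective. The Künneth formula gives a positive answer when both Chow groups embed in cohomology. However, $\mathrm{Ch}^2$ of a threefold can already be infinite ([13], [15]), and cohomology then sees very little of $\mu_{X,Y}$.

The results known to us all assert injectivity, and all require one factor to be generic with respect to the other. Schoen [12] proved that $\mathrm{CH}^p(X)\otimes\mathrm{CH}^1(E)_{\rm tors}\to\mathrm{CH}^{p+1}(X\times E)$ is injective if the $j$-invariant of the elliptic curve $E$ is transcendental over a field of definition of $X$. Schreieder [14] proved that the product with the canonical class of an Enriques surface $S$ embeds $\mathrm{CH}^q(Y)/2$ in $\mathrm{CH}^{q+1}(S\times Y)/2$, if $S$ is very general with respect to $Y$. There are analogues for other moduli [1] and for higher cycles [2]. These theorems were used to produce infinite torsion in Chow groups and Griffiths groups. As far as we know, it had not been decided whether genericity is needed, or whether $\mu_{X,Y}$ can have a kernel at all.

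We say that $\zeta\in\mathrm{Ch}^p(X)$ is *numerically trivial* if $\deg(\zeta\cdot\beta)=0$ in $\mathbb Z/\ell$ for every $p$-dimensional cycle $\beta$ on $X$.

**0.1. Theorem.** *Let $X$ be a smooth complex projective variety, and $V$ a finite dimensional subspace of $\mathrm{Ch}^p(X)$. The following are equivalent.*

(a) *Every element of $V$ is numerically trivial.*

(b) *There are a smooth complex projective variety $Y$ and a nonzero class $\eta\in\mathrm{Ch}^q(Y)$, for some $q$, such that $\zeta\times\eta=0$ in $\mathrm{Ch}^{p+q}(X\times Y)$ for all $\zeta\in V$.*

*Moreover, $\mu_{X,Y}$ is injective for all $Y$ if and only if $\mathrm{Ch}(X)$ contains no nonzero numerically trivial class.*

Thus numerical equivalence modulo $\ell$ can be defined in terms of the external product alone. With rational coefficients, Voevodsky [18] conjectured that some external power of a numerically trivial cycle vanishes. This is false modulo $\ell$, since a numerically trivial cycle may have a nonzero class in cohomology. Theorem (0.1) shows that the weaker property of being a zero divisor does hold. A different description of numerical equivalence modulo $\ell$, by anisotropic varieties over purely transcendental extensions, is due to Vishik [17].

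The smallest examples are products of a surface and a threefold.

**0.2. Theorem.** *Let $\ell$ be any prime.*

(i) *Let $a\le b$ be nonnegative integers. Then $\mu_{X,Y}$ is injective for all smooth complex projective $X,Y$ of dimensions $a,b$ if and only if $a\le1$ or $b\le2$.*

(ii) *There are smooth complex projective $X,Y$ such that $\operatorname{Ker}\mu_{X,Y}$ is infinite.*

(iii) *For every Enriques surface $S$ there are a smooth projective threefold $Y$ and a nonzero $\eta\in\mathrm{CH}^2(Y)/2$ such that $K_S\times\eta=0$ in $\mathrm{CH}^3(S\times Y)/2$.*

For Schoen's map we give a separate example, with $E$ the Fermat cubic, see (4.3).

The proof of (0.1) has two steps. We first find $\eta$ on an open variety $U$, by applying Cramer's rule to the class of the graph of a projective embedding. This uses a result of Vishik [16] on the generation of Chow rings by divisors after blowing up. We then embed $\mathrm{Ch}(U)$ in the Chow ring modulo $\ell$ of a smooth projective variety, compatibly with external products, see (2.1). That variety is obtained from Jouanolou's device [6] and a covering of the kind used by Kawamata [7], whose branch locus depends on a transcendental parameter. The nonvanishing of $\eta$ is checked by specializing the parameter, in the manner of Kollár [3] and Schoen [12].

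Sect. 1 contains the facts about cycles that we need. The passage from open to projective varieties is carried out in Sect. 2, and Theorem (0.1) is deduced in Sect. 3. Examples, including those of Theorem (0.2), are given in Sect. 4.

## 1. Preliminaries

Varieties are irreducible and quasi-projective over an algebraically closed subfield of $\mathbb C$. We use resolution and principalization as in [8], Ch. 3.

**1.1. Numerical equivalence.** Let $N(X)\subset\mathrm{Ch}(X)$ be the graded subspace of numerically trivial classes on a smooth projective variety $X$. Then
$$\operatorname{Ker}\mu_{X,Y}\subset N(X)\otimes\mathrm{Ch}(Y).\tag{1.1.1}$$
Indeed, suppose $\sum_i\zeta_i\times\eta_i=0$ with the $\eta_i$ linearly independent. Multiplying by $\beta\times Y$ and pushing forward to $Y$, we get $\sum_i\deg(\zeta_i\cdot\beta)\eta_i=0$. So $\deg(\zeta_i\cdot\beta)=0$ for all $i$ and $\beta$.

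**1.2. Classes supported on a divisor.** Let $\pi:Y\to P$ be a dominant morphism of smooth varieties, and $i:D\to P$ the inclusion of a smooth divisor. Assume that $\pi^*D=\sum_a m_aE_a$ with the $E_a$ smooth. Let $j_a:E_a\to Y$ and $\pi_a:E_a\to D$ be the natural morphisms. Then
$$\pi^*i_*\gamma=\sum_a m_a\,(j_a)_*\pi_a^*\gamma\qquad\text{for }\gamma\in\mathrm{CH}(D).\tag{1.2.1}$$
To see this, write $\gamma=c\cap[D]$ with $c$ an operational class, which is possible since $D$ is smooth ([4], 17.4). The refined Gysin map $\pi^!$ commutes with $c$ and with proper push-forward, and it sends $[D]$ to $\sum_a m_a[E_a]$.

**1.3. Lemma.** *Let $k$ be an algebraically closed subfield of $\mathbb C$, and $t\in\mathbb C\setminus k$. Let $\mathcal V\to\mathbb A^1_k$ be a smooth quasi-projective morphism, $\alpha\in\mathrm{CH}(\mathcal V)$, and $n$ a positive integer. If the restriction of $\alpha$ to the complex fiber $\mathcal V_t$ is divisible by $n$, then so is its restriction to $\mathcal V_0$.*

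*Proof.* A relation $\alpha=n\beta$ on $\mathcal V_t$ is defined over a smooth finitely generated $k(t)$-subalgebra of $\mathbb C$. Restricting to a closed point, we get such a relation over a finite extension $K$ of $k(t)$. Let $C$ be the normalization of $\mathbb A^1_k$ in $K$. Extend $\beta$ to $\mathcal V\times_{\mathbb A^1}C$. Then $\alpha-n\beta$ is supported on finitely many fibers over $C$. A class supported on a fiber restricts to zero on every fiber, because the fibers have trivial normal bundle. It remains to restrict to a point of $C$ above $0$, where the fiber is $\mathcal V_0$. ∎

The next statement is due to Vishik [16]. We include a proof. A class on a smooth projective variety $X$ will be called *divisorial* if its pull-back by some birational morphism $X'\to X$, with $X'$ smooth projective, is a polynomial in divisor classes with integer coefficients. Any two such $X'$ are dominated by a third. So the divisorial classes form a group, and finitely many of them become polynomials in divisors on a common $X'$.

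**1.4. Proposition.** *Every class in $\mathrm{CH}^p(X)$ is divisorial.*

*Proof.* We use induction on $p$, for all $X$ at once. The assertion is trivial for $p\le1$, so let $p\ge2$. If $Z\subset X$ is a subvariety of codimension $p$, the pull-back of $[Z]$ to a log resolution of $Z$ is supported on a divisor with smooth components. It therefore suffices to prove the following.

(1.4.1) *Let $j:F\to X$ be a smooth connected divisor, $\rho:F\to B$ a morphism to a smooth projective variety, and $\gamma\in\mathrm{CH}^{p-1}(B)$. Then $j_*\rho^*\gamma$ is divisorial.*

We argue by a second induction, on $e=\dim\rho(F)$. If $e=0$, then $\rho^*\gamma=0$. Assume $e>0$.

Let $T_1,\dots,T_r$ be closed subschemes of $B$ not containing $\rho(F)$. Principalization gives a birational morphism $\pi:X'\to X$ from a smooth projective variety, which is an isomorphism outside $\bigcup_a\rho^{-1}(T_a)$, and has two further properties. The divisor $\pi^*F$ has smooth components. The ideal of each subscheme $\rho^{-1}(T_a)\subset X$ generates an invertible ideal $\mathcal O_{X'}(-G_a)$.

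Let $j':F'\to X'$ be the proper transform of $F$, and $\rho':F'\to B$ the induced morphism. The other components of $\pi^*F$ have images of dimension $<e$ in $B$. By (1.2.1) and the inductive hypothesis, $\pi^*j_*\rho^*\gamma-j'_*\rho'^*\gamma$ is divisorial. So we are free to replace $(X,F,\rho)$ with $(X',F',\rho')$. We do this twice.

By induction on $p$, there is a projective resolution $B'\to\rho(F)$ on which $\gamma$ becomes a polynomial in divisors. It is the blow-up of a closed subscheme $T_1$ of $\rho(F)$. After the replacement associated with $T_1$, the morphism $\rho$ lifts to $B'$. Hence we may assume that $\rho$ is surjective and, by linearity, that $\gamma=T_1\cdots T_{p-1}$ for effective divisors $T_a$ on $B$.

Now make the replacement associated with these divisors. Then $j'^*G_a=\rho'^*T_a$, and
$$j'_*\rho'^*\gamma=F'\cdot G_1\cdots G_{p-1}.$$
This proves (1.4.1). ∎

## 2. From open to projective varieties

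**2.1. Theorem.** *Let $k\ne\mathbb C$ be an algebraically closed subfield of $\mathbb C$, and $n$ a positive integer. Let $U$ be a nonempty open subvariety of a smooth projective $k$-variety $P$. Then there exist a smooth complex projective variety $Y$ and a morphism $\pi:Y\to P_{\mathbb C}$ with the following properties.*

(i) *For every smooth complex variety $W$, the pull-back by $1\times\pi$ factors modulo $n$ through a homomorphism*
$$\mathrm{CH}(W\times U_{\mathbb C})/n\to\mathrm{CH}(W\times Y)/n.$$

(ii) *For every smooth $k$-variety $W$, the resulting homomorphism*
$$\mathrm{CH}(W\times U)/n\to\mathrm{CH}(W_{\mathbb C}\times Y)/n$$
*is injective.*

*If $P\setminus U$ is the support of an ample divisor, we may take $\dim Y=\dim P$.*

The proof occupies (2.2)–(2.4).

**2.2. Reduction.** Suppose that $b:P'\to P$ is a morphism of smooth projective $k$-varieties, and $U'$ is an open subvariety of $b^{-1}(U)$. Suppose also that $\mathrm{CH}(W\times U)\to\mathrm{CH}(W\times U')$ is bijective for every smooth $k$-variety $W$. Then the assertion for $(P',U')$ implies that for $(P,U)$. We make two such replacements.

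The first is Jouanolou's device. It is omitted if $Z:=P\setminus U$ is already the support of an ample divisor. Choose an ample line bundle $L$ such that $I_Z\otimes L$ is generated by sections $f_0,\dots,f_r$. Let $P'=P\times\mathbb P^r$, and let $U'$ be the complement of the ample divisor $\sum_i f_iy_i=0$, where the $y_i$ are the coordinates of $\mathbb P^r$. This divisor contains $Z\times\mathbb P^r$, and over $U$ it is a bundle of hyperplanes. Let $y$ be the hyperplane class. By the projective bundle formula and the localization sequence, $\mathrm{CH}(W\times U')$ is the quotient of
$$\bigoplus_{0\le i\le r}\mathrm{CH}(W\times U)\,y^i\quad\text{by}\quad\bigoplus_{0\le i<r}\mathrm{CH}(W\times U)\,y^i\,(y+c_1(L)).$$
So it is identified with $\mathrm{CH}(W\times U)$.

We may now regard $Z$ as an effective ample divisor. Let $b:P'\to P$ be a log resolution of $Z$, obtained by blowing up centers lying over $Z$. There is a $b$-ample divisor $A'$ supported on $b^{-1}(Z)$. For $m\gg0$, the divisor $A'+m\,b^*Z$ is ample and effective, and its support is $b^{-1}(Z)$.

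We may thus assume that $P\setminus U$ is a union of smooth prime divisors $D_j$, and that there is an ample divisor $A=\sum_ja_jD_j$ with all $a_j>0$. Put $M=\mathcal O_P(A)$, and let $g$ be a section of $M$ with divisor $A$. Replacing $A$ by a multiple, we may also assume that each $M^n(-D_j)$ is globally generated.

**2.3. Construction.** For each $j$, choose finitely many sections $F_{j,i}$ generating $M^n(-D_j)$, and view them as sections of $M^n$. Let $s$ be the total number of pairs $(j,i)$. With $T$ the coordinate of $\mathbb A^1_k$, put
$$G_{j,i}(T)=(1-T)\,g^n+T\,F_{j,i}.$$
This is again a section of $M^n(-D_j)$, since $g$ vanishes on $D_j$.

Fix $t\in\mathbb C\setminus k$. The values of $T$ for which the $G_{j,i}(T)$ generate $M^n(-D_j)$ form an open subset of $\mathbb A^1_k$, because $P$ is proper. This subset contains $1$, and hence the generic point. Therefore

(2.3.1) *for each $j$, the sections $G_{j,i}(t)$ generate $M^n(-D_j)$ on $P_{\mathbb C}$.*

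In the total space of $M^{\oplus s}$ over $P\times\mathbb A^1_k$, with fiber coordinates $w_{j,i}$, consider the subscheme
$$\mathcal Y=\{\,w_{j,i}^{\,n}=G_{j,i}(T)\ \text{ for all } j,i\,\}.$$
It is finite over $P\times\mathbb A^1_k$. Let $\mathcal V\subset\mathcal Y$ be the open subscheme where no $w_{j,i}$ vanishes. It is a $\mu_n^s$-torsor over the open subset of $P\times\mathbb A^1_k$ where no $G_{j,i}$ vanishes. In particular, $\mathcal V$ is smooth over $\mathbb A^1_k$, and $\mu_n^s$ permutes the connected components of $\mathcal V_t$ transitively. The fiber $\mathcal V_0$ is a torsor over $U$, and

(2.3.2) *the morphism $\mathcal V_0\to U$ has a section, given by $w_{j,i}=g$ for all $j,i$.*

Choose a connected component $Y^\circ$ of $\mathcal V_t$. Let $Y$ be a projective resolution of its closure in $\mathcal Y_t$, which is an isomorphism over $Y^\circ$. We may arrange that $Y\setminus Y^\circ$ is a divisor with smooth components, and that for each $j$ the ideal generated by the $w_{j,i}$ is an invertible ideal $\mathcal O_Y(-E_j)$. Let $\pi:Y\to P_{\mathbb C}$ be the projection. It is surjective and generically finite.

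**2.4. Proof of Theorem (2.1).** Fix $j$. Locally on $Y$, one of the $w_{j,i}$ generates $\mathcal O_Y(-E_j)$. So the $w_{j,i}^{\,n}$ generate $\mathcal O_Y(-nE_j)$, and (2.3.1) gives the equality of divisors
$$\pi^*D_j=nE_j.$$
Applying (1.2.1) to $1\times\pi$, we see that the pull-back of any class supported on $W\times D_j$ is divisible by $n$. These classes generate the kernel of the surjective restriction map $\mathrm{CH}(W\times P_{\mathbb C})\to\mathrm{CH}(W\times U_{\mathbb C})$. This proves (i).

For (ii), let $\alpha\in\mathrm{CH}(W\times P)$, and assume that its pull-back to $W_{\mathbb C}\times Y$ is divisible by $n$. The same is then true on $W_{\mathbb C}\times Y^\circ$. Since $\mu_n^s$ acts over $P_{\mathbb C}$, it is true on all of $W_{\mathbb C}\times\mathcal V_t$. By Lemma (1.3), applied to $W\times\mathcal V$, the pull-back of $\alpha$ to $W\times\mathcal V_0$ is divisible by $n$. Pulling back further by the section (2.3.2), we find that $\alpha|_{W\times U}$ is divisible by $n$.

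Finally, only the first replacement in (2.2) changes the dimension. This gives the last assertion. ∎

## 3. Proof of Main Theorem

**3.1. Proposition.** *Let $P$ be a product of complex projective spaces, and $f:X\to P$ the inclusion of a smooth closed subvariety different from $P$. Put $U=P\setminus X$. Then there exist an integer $m\ge1$ and a nonzero homogeneous class $\delta\in\mathrm{Ch}(U^m)$ such that*
$$\zeta\times\delta=0\ \text{ in }\ \mathrm{Ch}(X\times U^m)\qquad\text{for all }\ \zeta\in N(X)\cap f^*\mathrm{Ch}(P).$$

*Proof.* The space $\mathrm{Ch}(P)$ is finite dimensional, and its intersection pairing is perfect. By the projection formula, the graded subspace
$$K=\{\lambda\in\mathrm{Ch}(P)\mid f^*\lambda\in N(X)\}$$
is the orthogonal complement of $f_*\mathrm{Ch}(X)$. Choose a homogeneous basis $\lambda_1,\dots,\lambda_r$ of $\mathrm{Ch}(P)$ whose first $m$ members form a basis of $K$, and let $\eta_1,\dots,\eta_r$ be the dual basis. The $\eta_a$ with $a>m$ span $f_*\mathrm{Ch}(X)$. So they vanish on $U$, and $\eta_1,\dots,\eta_m$ restrict to a basis of $\mathrm{Ch}(U)$. We have $m\ge1$ because $U$ is nonempty.

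The diagonal of $P$ has class $\sum_a\lambda_a\times\eta_a$. Hence the graph of $f$ has class $\sum_a\zeta_a\times\eta_a$, where $\zeta_a=f^*\lambda_a$. The graph does not meet $X\times U$, and we obtain
$$\sum_{a=1}^m\zeta_a\times\eta_a=0\quad\text{in }\ \mathrm{Ch}(X\times U).\tag{3.1.1}$$

Let $p_i:U^m\to U$ be the projections, and define
$$\delta=\det\,(p_i^*\eta_a)_{1\le i,a\le m}=\sum_{\sigma\in S_m}\operatorname{sgn}(\sigma)\,\eta_{\sigma(1)}\times\cdots\times\eta_{\sigma(m)}.$$
This class is homogeneous. Pulling back (3.1.1) by the $p_i$, we get $m$ linear equations
$$\sum_{a=1}^m p_i^*\eta_a\cdot\zeta_a=0\qquad(1\le i\le m)$$
in the commutative ring $\mathrm{Ch}(X\times U^m)$. By Cramer's rule, $\zeta_a\times\delta=0$ for $a\le m$. These $\zeta_a$ span $N(X)\cap f^*\mathrm{Ch}(P)$.

It remains to show that $\delta\ne0$. The complement of $U^m$ in $P^m$ is the union of the subvarieties $P^{i-1}\times X\times P^{m-i}$. By the projective bundle formula, the Chow group of each of them, and that of $P^m$, is the tensor product of the Chow groups of the factors. The localization sequence therefore gives $\mathrm{Ch}(U^m)=\mathrm{Ch}(U)^{\otimes m}$. The terms of $\delta$ are, up to sign, distinct members of a basis of this space. ∎

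**3.2. Proof of Theorem (0.1).** By (1.1.1), (b) implies (a).

Assume (a). By (1.4), there is a birational morphism $b:X'\to X$ from a smooth projective variety such that every element of $b^*V$ is a polynomial in divisor classes. The projection formula shows that $b^*V\subset N(X')$, and that
$$\zeta\times\eta=(b\times1)_*(b^*\zeta\times\eta)$$
for any $\eta$. So we may assume $X'=X$. Every divisor is a difference of very ample ones. Hence $X$ has a closed embedding $f$ in a product $P$ of projective spaces, with $\dim P>\dim X$, such that $V\subset f^*\mathrm{Ch}(P)$.

Let $U,m,\delta$ be as in (3.1), and lift $\delta$ to a homogeneous class $\bar\delta\in\mathrm{Ch}(P^m)$. Let $k$ be a countable algebraically closed subfield of $\mathbb C$ over which $X\subset P$ is defined. The class $\bar\delta$ is also defined over $k$. Apply Theorem (2.1), with $n=\ell$, to the models over $k$ of $U^m\subset P^m$. We get $\pi:Y\to P^m$, and we put $\eta=\pi^*\bar\delta$.

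Since $\delta\ne0$, we have $\eta\ne0$ by (2.1)(ii) with $W$ a point. For $\zeta\in V$, the class $\zeta\times\bar\delta$ vanishes on $X\times U^m$. So $\zeta\times\eta=0$ by (2.1)(i) with $W=X$. This proves (b).

If $N(X)=0$, then every $\mu_{X,Y}$ is injective by (1.1.1). If $N(X)\ne0$, apply (b) to the line spanned by a nonzero homogeneous $\zeta\in N(X)$. Then $\zeta\otimes\eta$ is a nonzero element of $\operatorname{Ker}\mu_{X,Y}$. ∎

**3.3. Remarks.** (i) The space $N(X)$ contains the kernel of the cycle map to $H^*(X,\mathbb Z/\ell)$. It also contains the image of every torsion class. So $\mu_{X,Y}$ has a kernel for a suitable $Y$ whenever $\mathrm{Ch}(X)$ is infinite, or $X$ carries a torsion cycle which is not divisible by $\ell$.

(ii) The variety $Y$ is constructed from $X$. In particular, $X$ is not very general with respect to $Y$, and there is no conflict with [1], [14].

(iii) The argument gives nothing with rational coefficients. The cycles supported on the boundary of $U$ become divisible by $n$ on $Y$, but they do not become zero.

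## 4. Examples

For divisors on a surface, the determinant in (3.1) and Jouanolou's device can both be avoided under a slightly stronger hypothesis.

**4.1. Proposition.** *Let $S$ be a smooth complex projective surface, and $L$ a divisor whose intersection number with every curve is divisible by $2\ell$. Then there exist a smooth projective threefold $Y$ and a nonzero $\eta\in\mathrm{Ch}^2(Y)$ such that $L\times\eta=0$ in $\mathrm{Ch}^3(S\times Y)$.*

*Proof.* Adding to $L$ a large multiple of $2\ell$ times an ample divisor, we may assume that $L$ is sufficiently ample. Let $f:S\to\mathbb P^3$ be a general projection of the embedding defined by $L$. It is finite, and outside a finite subset of $\mathbb P^3$ its fibers have at most two points, see [5], Ch. 4, §6. Put $D=f(S)$ and $U=\mathbb P^3\setminus D$, and let $h$ be the hyperplane class.

Let $C\subset D$ be an irreducible curve, and $C'\subset S$ an irreducible curve mapping onto it. Then $L\cdot C'$ equals $\deg C$ or $2\deg C$. So $\ell$ divides $\deg C$. By the localization sequence,
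$$h^2\ne0\ \text{ in }\ \mathrm{Ch}^2(U),\qquad h^3=0\ \text{ in }\ \mathrm{Ch}^3(U).$$

The graph of $f$ has class $1\times h^3+L\times h^2+L^2\times h$, and it does not meet $S\times U$. The zero-cycle $L^2$ has degree divisible by $\ell$. It vanishes in $\mathrm{Ch}^2(S)$, because the classes of zero-cycles of degree zero form a divisible group. Hence $L\times h^2=0$ in $\mathrm{Ch}^3(S\times U)$.

Now apply (2.1), with $n=\ell$, to $U\subset\mathbb P^3$ over a countable algebraically closed field of definition. As $D$ is an ample divisor, we obtain a threefold $Y$. The class $\eta=\pi^*h^2$ has the required properties. ∎

**4.2. Proof of Theorem (0.2).** The Picard group of an Enriques surface is $\mathbb Z^{10}\oplus\mathbb Z/2$, and $K_S$ generates its torsion. So $K_S\ne0$ in $\mathrm{CH}^1(S)/2$, and (iii) is a special case of (4.1).

We next prove (i). If $\dim X\le1$, then $N(X)=0$, and $\mu_{X,Y}$ is injective by (1.1.1). For a variety of dimension $\le2$, the cycle map to cohomology with $\mathbb Z/\ell$-coefficients is injective on $\mathrm{Ch}$. This follows from the Kummer sequence for divisors, and from the divisibility recalled above for zero-cycles. So the Künneth formula settles the case $b\le2$.

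Conversely, let $S\subset\mathbb P^3$ be a very general surface of degree $2\ell\ge4$. By the Noether–Lefschetz theorem, its Picard group is generated by the hyperplane class $L$. Thus $L\neq0$ in $\mathrm{Ch}^1(S)$, and $L$ satisfies the hypothesis of (4.1). We get a threefold $Y$ and a nonzero element $L\otimes\eta$ of $\operatorname{Ker}\mu_{S,Y}$. For $a\ge2$ and $b\ge3$, it suffices to pull these classes back to $S\times\mathbb P^{a-2}$ and $Y\times\mathbb P^{b-3}$.

For (ii), keep the same $S,L,Y,\eta$. Let $A$ be a very general principally polarized abelian threefold. By Totaro [15], $\mathrm{Ch}^2(A)$ is infinite for every $\ell$. Consider
$$\varphi:\mathrm{Ch}^2(A)\to\mathrm{Ch}^3(S\times A),\qquad\alpha\mapsto L\times\alpha.$$
We have
$$L\otimes\operatorname{Ker}\varphi\subset\operatorname{Ker}\mu_{S,A},\qquad\operatorname{Im}\varphi\otimes\eta\subset\operatorname{Ker}\mu_{S\times A,Y}.$$
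At least one of $\operatorname{Ker}\varphi$ and $\operatorname{Im}\varphi$ is infinite, and (ii) follows. ∎

A torsion divisor class on an elliptic curve is zero modulo $\ell$, so Schoen's map is not covered by Theorem (0.1). The following example shows that his hypothesis on the $j$-invariant cannot be dropped either.

**4.3. Proposition.** *Let $E$ be the complex Fermat cubic curve, and assume $\ell>5$. Then the kernel of*
$$\mathrm{CH}^2(E^3)\otimes\mathrm{CH}^1(E)_{\rm tors}\to\mathrm{CH}^3(E^4)$$
*contains infinitely many elements of order $\ell$.*

*Proof.* We use three known results.

- The group $\mathrm{CH}^2(E^3)/\ell$ is infinite. This is proved over $\overline{\mathbb Q}$ in [11], extending [13], and it follows over $\mathbb C$ by specialization.
- The group $\mathrm{CH}^2(E^3)[\ell]$ is finite [9].
- The Albanese kernel of $E^2$ is torsion-free [10].

We work with Chow motives and Chow groups with coefficients in $\mathbb Z_{(\ell)}$. Let $\sigma$ be an automorphism of $E$ of order $3$ fixing the origin. Since $E/\sigma=\mathbb P^1$, the motive of $E$ is $\mathbf 1\oplus H\oplus\mathbb L$. Here $H$ is the summand on which $1+\sigma+\sigma^2=0$, and $\mathrm{CH}^1(H)=\operatorname{Pic}^0(E)\otimes\mathbb Z_{(\ell)}$. Let $\sigma_i$ denote the action of $\sigma$ on the $i$-th factor of a tensor product. Then
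$$H\otimes H=H_+\oplus H_-,$$
with $\sigma_1=\sigma_2$ on $H_+$ and $\sigma_1\sigma_2=1$ on $H_-$.

Blow up the nine fixed points of $\sigma\times\sigma$ on $E^2$, and let $R$ be the quotient by $\sigma\times\sigma$. It is a smooth surface without holomorphic $1$-forms, and the pull-back of $-K_R$ is the sum of the exceptional curves. So $R$ is rational by Castelnuovo's criterion. The motive $H_-$ is a direct summand of the motive of $R$, and its cohomology has rank $2$ and lies in degree $2$. Therefore
$$H_-\cong\mathbb L^{\oplus2}.\tag{4.3.1}$$

Let $T$ be the summand of $H^{\otimes3}$ on which $\sigma_1=\sigma_2=\sigma_3$, and put $B=\mathrm{CH}^2(T)$. By (4.3.1), the complement of $T$ in the motive of $E^3$ is a sum of Tate twists of summands of the motive of $E^2$. Its Chow groups modulo $\ell$ are thus finite, and $B/\ell$ is infinite. As $B[\ell]$ is finite, so is $B_{\rm tors}/\ell$. Hence $\bar B/\ell$ is infinite, where $\bar B=B/B_{\rm tors}$.

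The group $B\otimes E[\ell^\infty]=\bar B\otimes E[\ell^\infty]$ is a direct summand of the source of our map. Its $\ell$-torsion subgroup is $(\bar B/\ell)\otimes E[\ell]$. Over $\overline{\mathbb F}_\ell$, the automorphism $\sigma_3$ of $\bar B/\ell$ is diagonalizable, and its eigenvalues are primitive cube roots of unity. Both of these roots occur as eigenvalues of $\sigma$ on $E[\ell]$. So the subgroup $I$ of elements of $(\bar B/\ell)\otimes E[\ell]$ fixed by $\sigma_3\otimes\sigma$ is infinite.

The external product sends $I$ into the torsion subgroup of
$$\mathrm{CH}^3(H\otimes H\otimes H_-)\cong\mathrm{CH}^2(H\otimes H)^{\oplus2},$$
where the isomorphism comes from (4.3.1). An element of $\mathrm{CH}^2(H\otimes H)$ has zero push-forward to both factors of $E^2$. It therefore lies in the Albanese kernel, which is torsion-free. So $I$ is contained in the kernel. ∎
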